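\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\BB}{\mathbb B}
\newcommand{\Sp}{\mathbb S^{d-1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bk}{\mathbf k}
\newcommand{\T}{\mathsf T}
\newcommand{\Rv}{\mathsf R}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\V}{\mathcal V}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\qed}{\hfill$\Box$\medskip}

\title{Diffusion in a weakly random Hamiltonian flow\\ on all polynomial time scales}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a particle in a static random Hamiltonian perturbation of size $\sqrt\delta$ in dimension $d\ge3$. Komorowski and Ryzhik obtained a spatial Brownian motion at times $\delta^{-1-2\alpha}$ for small $\alpha$. We obtain it for every $\alpha>0$, with a rate that does not deteriorate as $\alpha$ grows, when the medium is an isotropic local function of a Poisson process. The proof is an induction on scales in which short isolated pieces of the trajectory serve as a source of noise.
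\end{abstract}

\section{Introduction}

A particle crossing a weak frozen random medium is deflected slightly by each inhomogeneity. These deflections first randomize its direction, and later make its position diffuse. The second stage is expected to last indefinitely in three or more dimensions. The obstacle to a proof is memory: the particle returns to places it has already seen, and finds the medium there unchanged.

We consider the flow
\begin{equation}\label{ham}
\dot X=\nabla_\bk H_\delta,\qquad \dot K=-\nabla_xH_\delta,\qquad H_\delta(x,\bk)=H_0(|\bk|)+\sqrt\delta\,H_1(x,|\bk|).
\end{equation}
At times of order $\delta^{-1}$ the momentum converges to a diffusion on a sphere. This is due to Kesten and Papanicolaou \cite{KP}; see \cite{DGL,KR2} for two dimensions and \cite{BKR} for acoustic rays. Komorowski and Ryzhik \cite[Theorem 2.7]{KR} went further for $d\ge3$. They found a small, unspecified $\alpha_0>0$ such that the Brownian approximation of $\delta^{1+\alpha}X(t/\delta^{1+2\alpha})$ holds for $\alpha<\alpha_0$, with an error $O(\delta^{\alpha_0-\alpha})$. We know of no later extension of this range. Their method stops the trajectory before it nearly intersects itself. Heuristically, such an intersection occurs by time $\delta^{1-d}$, so no argument of this type should pass $\alpha=(d-2)/2$.

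Longer times have been reached in related models. Lutsko and T\'oth \cite{LT} treat the dilute Lorentz gas in $d=3$, with scatterers of radius $r$, for $o(r^{-2}|\log r|^{-2})$ mean free times. Elboim, Gloria and Hern\'andez \cite{EGH}, building on Elboim and Sly \cite{ES}, prove diffusive behavior on all polynomial time scales for the lattice mirror model in $d\ge4$. They use the fact that a walk often avoids its past altogether, which fails in $d=3$.

We show that the limit in \cite{KR} holds for every $\alpha>0$ and every $d\ge3$. We do not ask the trajectory to avoid its past. We only need that most of its short pieces are touched by no other piece. The medium along such a piece can be replaced by an independent one without changing the law of the path. The motion then becomes a Markov chain in the frozen medium, and this chain can be renormalized.

The result falls short of the most desirable one in two ways. First, our media are isotropic local functions of a marked Poisson process, a narrower class than the mixing media of \cite{KR}. Second, we do not treat the limit $t\to\infty$ at fixed $\delta$.

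Several tools are borrowed. The exploration of the medium along the path is as in \cite{LT}. Proving displacement and occupation bounds together by induction on scales is as in \cite{ES,EGH}. The expansion around the limiting kernel comes from random walks in random environments \cite{BK,SZ}. Lemma \ref{smooth} is a finite-dimensional form of Malliavin's integration by parts, and the Appendix uses an explicit instance of Furstenberg's instability mechanism \cite{Fu}.

Section \ref{main} states the assumptions and the result. Section \ref{kin} deals with the kinetic scale, and Section \ref{spl} with the replacement of the medium. The induction is in Section \ref{ind}, and the main theorem is deduced in Section \ref{end}. The Appendix proves Lemma \ref{pair}, on the separation of two trajectories.

\section{The main result and preliminaries}\label{main}

\subsection{The notation}

We put $\eps=\sqrt\delta$, $\ell=1/\delta$, $L_t=\sqrt{\ell t}$, and assume that $\delta$ is small. Open balls are written $\BB(x,r)$. A quantity is \emph{negligible} if it is $O(\delta^N)$ for every $N$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. We write $Y\prec Z$ if, for every $\eta>0$, we have $|Y|\le\delta^{-\eta}Z$ w.o.p. Such statements are uniform in starting points, in energies from a compact set, and in times up to any fixed power of $\ell$. A constant $C$ appearing in an exponent depends only on $d$.

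Two facts are used without comment. Polynomially many w.o.p.\ events hold simultaneously w.o.p. If a property holds w.o.p.\ at each point of a set of polynomial volume, then for each $N$, w.o.p., it fails on a volume at most $\delta^N$.

The phase space is $\Gamma=\R^d\times\Sp$, with points $z=(x,v)$ and measure $dz=dx\,dv$, where $dv$ has mass one. Derivatives on $\Gamma$, in $C^k$ norms, are taken in the variables $(x/\ell,v)$. We set $\Rv(x,v)=(x,-v)$ and $\Rv f=f\circ\Rv$. For a kernel $E$ on $\Gamma$, $\|E\|$ is the larger of its operator norms on $L^1$ and $L^\infty$, and $\|E\|_\infty$ is the supremum of the modulus of its density. Thus $\|E_1E_2E_3\|_\infty\le\|E_1\|\,\|E_2\|_\infty\|E_3\|$. We call $E$ \emph{reversible} if $E^*=\Rv E\Rv$.

\subsection{The Hamiltonian and the random medium}

Let $H_0\in C^4(0,\infty)$ with $H_0'>0$. Let $\omega$ be a homogeneous Poisson process in $\R^d$ with independent, identically distributed marks. We assume the following about $H_1(x,k;\omega)$.
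\begin{itemize}
\item[(M1)] It depends only on the restriction of $\omega$ to $\BB(x,1/2)$.
\item[(M2)] $H_1(gx,k;g\omega)=H_1(x,k;\omega)$ for every isometry $g$ of $\R^d$.
\item[(M3)] It is $C^4$ in $(x,k)$, with deterministic bounds for $k$ in compact subsets of $(0,\infty)$. Moreover $\E H_1=0$ and $\E H_1^2>0$ for each $k>0$.
\end{itemize}
The radius $1/2$ only fixes the unit of length. For an example, let $V$ be a sum of smooth radial bumps of radius $1/8$ with bounded random heights, placed at those points of $\omega$ that have no neighbor within $1/4$. Then $H_\delta=k^2/2+\eps(V-\E V)$ and the acoustic Hamiltonian $(c_0+\eps(V-\E V))k$ are both covered.

Write $R(|y|,k)=\E[H_1(y,k)H_1(0,k)]$ and, as in \cite{KR},
\[
\bar D_0(k)=-\int_0^\infty\frac{\partial_rR(r,k)}{r}\,dr,\qquad a(k)=\frac{H_0'(k)^3k^2}{d(d-1)\bar D_0(k)}.
\]
We have $\bar D_0>0$, because the power spectrum is radial, nonnegative and not zero.

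\subsection{The main result}

Given a bounded Lipschitz function $\phi_0$, let $\phi_\delta$ solve the Liouville equation
\[
\partial_t\phi_\delta=\nabla_\bk H_\delta\cdot\nabla_x\phi_\delta-\nabla_xH_\delta\cdot\nabla_\bk\phi_\delta,\qquad \phi_\delta(0,x,\bk)=\phi_0(\delta^{1+\alpha}x,\bk).
\]
Let $w$ solve $\partial_tw=a(k)\Delta_xw$ with $w(0,x,k)=\int\phi_0(x,kv)\,dv$.

\begin{theorem}\label{thm}
Let $d\ge3$ and assume {\rm(M1)--(M3)}. There is $\beta>0$, depending only on $d$, with the following property. For every $\alpha>0$, $M>1$ and $0<T_*<T^*$ there is $C$ such that
\begin{equation}\label{mainest}
\left|\E\,\phi_\delta\Big(\frac{t}{\delta^{1+2\alpha}},\frac{x}{\delta^{1+\alpha}},\bk\Big)-w(t,x,|\bk|)\right|\le C\big(\|\phi_0\|_{L^\infty}+\|\nabla\phi_0\|_{L^\infty}\big)\,\delta^{\min(\alpha,\beta)/2}
\end{equation}
for $t\in[T_*,T^*]$, $x\in\R^d$, $M^{-1}\le|\bk|\le M$ and small $\delta$. Moreover, if $X(0)=0$ and $K(0)=\bk$, then $\delta^{1+\alpha}X(t/\delta^{1+2\alpha})$ converges in law in $C([0,\infty);\R^d)$ to the Brownian motion with generator $a(|\bk|)\Delta$.
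\end{theorem}

The proof gives more than convergence on average. Theorem \ref{scales}(C) below is a local limit theorem that holds for all media outside a set of negligible probability.

\subsection{The flow on an energy shell}

Until the last step of the proof we fix the energy $H_0(k_0)$. On this shell $|K|=k_0e^{\eps U(x)}$, where
\[
U=-\frac{H_1(\cdot,k_0)}{k_0H_0'(k_0)}+O(\eps)\quad\text{in }C^3(\R^d).
\]
With $v=K/|K|$ and the time $s=H_0'(k_0)t$, equation \eqref{ham} becomes
\[
\dot x=m(x)v,\qquad \dot v=\eps\,m(x)(I-v\otimes v)\nabla U(x),\qquad m=1+O(\eps).
\]
The coefficients at $x$ depend only on $\omega$ in $\BB(x,1)$. The flow $\Phi_s$ has three properties.
\begin{itemize}
\item[(F1)] It preserves the Liouville measure $m^{-1}e^{(d-1)\eps U}dz$. Hence it changes volumes by a factor at most $2$, for all $s$.
\item[(F2)] $\Phi_{-s}=\Rv\Phi_s\Rv$.
\item[(F3)] If $F(\omega,z)\ge0$ is invariant under isometries, then $\E F(\omega,\Phi_sz)\le2\,\E F(\omega,z)$ for all $s$.
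\end{itemize}
To get (F3), integrate over a large ball and use (F1). By (F3), an invariant w.o.p.\ statement about the path holds w.o.p.\ from every integer starting time of polynomial size.

\subsection{The momentum diffusion}

Let $P_t=e^{t\mathcal L}$, where
\[
\mathcal L=v\cdot\nabla_x+\delta D\Delta_v,\qquad D=\frac{\bar D_0(k_0)}{(k_0H_0'(k_0))^2}.
\]
This kernel is reversible and vanishes for $|x-x'|>t$. Put $a_*=1/(d(d-1)D)$, and let $G_t$ be the centered Gaussian density with covariance $2a_*L_t^2I$.

\begin{lemma}\label{diff}
{\rm(i)} $P_t$ has a smooth density $p_t$, and for $t\ge\ell/8$
\begin{equation}\label{llt}
|p_t(z,z')-G_t(x'-x)|\le C\ell L_t^{-d-1}.
\end{equation}
{\rm(ii)} Up to a time $t\ge\ell/8$ the diffusion moves by $\prec L_t$. As $t/\ell\to\infty$, its position at the times $rt$, $r\ge0$, divided by $L_t$, converges to the Brownian motion with generator $a_*\Delta$.

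\noindent{\rm(iii)} $\|P_tf\|_{C^3}\le C(1+t/\ell)^3\|f\|_{C^3}$.
\end{lemma}
\pf Scale $\ell$ to $1$. Smoothness follows from H\"ormander's theorem. The Fourier transform in $x$ gives the semigroup $e^{t(D\Delta_v+i\xi\cdot v)}$ on $L^2(\Sp)$. At a fixed time its kernel is bounded by $C_N(1+|\xi|)^{-N}$. Its norm is less than $1$ for $\xi\ne0$: the operator is compact, and a solution whose norm does not decrease would stay constant in $v$. For small $\xi$ the generator has a simple leading eigenvalue $-a_*|\xi|^2+O(|\xi|^3)$, separated by a gap, whose projection is the average over $v$ plus $O(|\xi|)$. Fourier inversion gives \eqref{llt}.

The process $x+v/((d-1)D)$ is a martingale with bounded, ergodic rate of quadratic variation, which gives (ii). For (iii), write $P_tf(gz)=\E f(gZ_t)$ for rigid motions $g$, where $Z$ starts at $z$, and differentiate in $g$. \qed

\section{The kinetic time scale}\label{kin}

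\subsection{Outline of the proof}

We use the parameters
\[
\sigma=\delta^\beta,\quad \tau=\ell\log^{-4}\ell,\quad h=\sigma^{24}\ell,\quad n_*=\lfloor\sigma^{-1/(d+4)}\rfloor,\quad J=\lceil\sigma^{-2}\rceil,\quad r_*=\log^3\ell .
\]
The exponent $\beta$ is small enough that each expression $\sigma^{-C}\delta^{c}$ met in the proof, with $c\ge1/250$, is at most $\sigma^4$.

Paths are nearly straight over a time $\tau$. A piece of length $h$ run in a fresh medium smooths the state of the particle on small cells (Lemma \ref{smooth}). Most pieces of this length are isolated from the rest of the path, and so may be treated as fresh (Section \ref{spl}). Cutting at up to $n_*$ such pieces, we bound the evolution over a long time by a product of evolutions over shorter times. If each factor is within $\sigma$ of $P_t$, then reversibility shows that the product is within about $\sigma$ of $P_t$, rather than $n_*\sigma$. Following $J$ particles at once turns this bound into a statement about a fixed medium. Each step gains a fixed power of $\ell$ in time and loses an arbitrarily small power in the error.

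\subsection{Straightness and the vacuum clock}

The \emph{vacuum} is the set $\V=\{x:\omega\cap\BB(x,3)=\emptyset\}$. Put
\[
p_0=\PP(0\in\V),\qquad \chi=p_0^{-1}1_\V,\qquad \PP_z=\chi(x)\PP .
\]
The \emph{clock} of a path is $\int_0^s\chi(x(s'))\,ds'$. Elapsed time $s$ will be called \emph{duration}. The \emph{tube} of an arc is the union of the balls $\BB(x(s),3)$. An arc and its clock are determined by the medium in its tube.

Call a path \emph{regular} if, whenever $|s'-s|\le10\tau$,
\begin{equation}\label{reg}
\eps^{-1}|v(s')-v(s)|+\Big|\int_s^{s'}(\chi-1)\Big|\le\log\ell\,(1+|s'-s|)^{1/2}.
\end{equation}
Such a path turns by at most $4/\log\ell$ in time $10\tau$.

\begin{lemma}\label{regular}
W.o.p.\ the path is regular up to any polynomial time. On $[0,10\tau]$ this also holds conditionally on the medium in $\BB(x(0),1)$.
\end{lemma}
\pf By (F3) it suffices to consider $[0,11\tau]$ and $z=(0,e_1)$. Parametrize the path by $r=x_1$, and stop it if its slope $p=v^\perp/v_1$ reaches modulus $1$. Then
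\begin{equation}\label{slope}
\frac{dx^\perp}{dr}=p,\qquad\frac{dp}{dr}=\eps F(x,p),\qquad F=(1+|p|^2)(\nabla^\perp U-p\,\partial_1U).
\end{equation}
The path is adapted to the filtration $\F_r$ generated by $\omega$ in $\{x_1<r+1\}$. The state at level $r$ is within $C\eps$ of the straight continuation $(\bar x,\bar p)$ from level $r-5$. The medium in $\BB(\bar x,4)$ is independent of $\F_{r-5}$. Therefore $F$ and $(\chi-1)\,ds/dr$ have conditional means $O(\eps)$ given $\F_{r-5}$. Both are bounded and $\F_{r+2}$-measurable. Apply Azuma's inequality, conditionally on $\F_0$, to their integrals over unit intervals, grouped modulo $10$. The drift is harmless since $\eps|s'-s|\le|s'-s|^{1/2}$. \qed

We record a geometric consequence of \eqref{reg}.
\begin{equation}\label{junction}
\parbox{0.85\textwidth}{If a regular arc of duration at most $10\tau$ is cut at a point $x$, the tubes of the two parts intersect exactly in $\BB(x,3)$.}
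\end{equation}
Indeed, two points of the arc within $3$ of a point $y$ are at arclength at most $7$ from each other. Between them $|x(s)-y|^2$ is convex in arclength, since the curvature is $O(\eps)$.

Let $\Psi_tz$ be the state when the clock first reaches $t$. This is the flow induced on $\V\times\Sp$. The Liouville density is constant there, so $\Psi_t$ preserves $\chi\,dz$. For $t\ge\log^3\ell$ define
\[
\T_tf(z)=\chi(x)\,1\{\text{the duration is at most }2t\}\,f(\Psi_tz),\qquad S_t=\E\,\T_t .
\]
Both kernels are reversible. The kernel $S_t$ commutes with isometries, and its mass is $1$ up to a negligible error.

\subsection{The averaged kernel}

We use the strong Markov property of the Poisson process \cite{Ro}: if a random compact set is determined by the configuration inside it, then, given that configuration, the process outside is Poisson. It yields the following \emph{restart coupling}. When a path reaches $z_1=(x_1,v_1)$ at a given clock time, resample the explored tube outside $\BB(x_1,3)$. Given the past, the new medium has law $\PP_{z_1}$. The continuation in it agrees with the true one until its tube meets the explored tube outside that ball.

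\begin{lemma}\label{weak}
{\rm(i)} If $t,t'\ge\log^3\ell$ and $t+t'\le2\tau$, then $\|S_{t+t'}-S_tS_{t'}\|$ is negligible.

\noindent{\rm(ii)} If $\delta^{-1/10}\le t\le2\tau$, then $|S_tf-P_tf|\le C\delta^{1/50}\|f\|_{C^3}$.
\end{lemma}
\pf Part (i) follows from the restart coupling and \eqref{junction}. For (ii), first let $\delta^{-1/10}\le t\le2\delta^{-1/10}$ and $\Psi_tz=(x',v')$. By \eqref{reg} the duration differs from $t$ by $\prec t^{1/2}$, and
\[
|x'-x-tv|\prec t^{1/2},\qquad \Big|v'-v-\eps\int_0^t(I-v\otimes v)\nabla U(x+rv)\,dr\Big|\prec\eps t^{1/4}+\delta t^3 .
\]
The conditioning in $\PP_z$ affects only a bounded part of the integral. Hence
\[
\E_z|v'-v|^2=2(d-1)D\,\delta t\,\big(1+O(\delta^{1/50})\big).
\]
The law of $v'$ is invariant under rotations about $v$. Taylor's formula therefore gives $|S_tf-P_tf|\le C\delta t\,\delta^{1/50}\|f\|_{C^3}$. For larger $t$, sum over such steps using (i) and Lemma \ref{diff}(iii). \qed

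From now on $S=S_h$.

\begin{lemma}\label{smooth}
There are $C_0=C_0(d)\ge24$ and a kernel $S'\ge0$, commuting with rigid motions, such that $\|S-S'\|$ is negligible. The kernel $S'$ has a density of $C^1$ norm at most $\sigma^{-C_0}\ell^{-d}$, supported in $|x-x'|\le3h$, $|v-v'|\le\sigma^{11}$.
\end{lemma}
\pf Let $n=\lceil\log^3\ell\rceil$, $\theta=h/(n\ell)$ and $z_*=(0,e_1)$. Choose independent rigid motions $\gamma_i$ such that $\gamma_iz_*$ has law $S_{h/n}(z_*,\cdot)$, conditioned on the w.o.p.\ event that the displacement is at most $3h/n$ and the turn at most $\sigma^{11}/n$. Let $O_i$ be independent and uniform in the stabilizer $SO(d-1)$ of $z_*$. Put
\[
g_i=O_1\gamma_1\cdots O_i\gamma_i,\qquad Z_i=g_iz_* .
\]
By Lemma \ref{weak}(i), $Z_n$ has law $S(z_*,\cdot)$ up to a negligible error. We now measure lengths in units of $\ell$. For a basis $(\mathsf a_j)$ of $so(d-1)$, set
\[
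\xi_{ij}=\mathrm{Ad}(g_{i-1})\mathsf a_j,\qquad \mathcal M=\sum_{i\le n}\sum_j\xi_{ij}\otimes\xi_{ij}.
\]
The $\xi_{ij}$ span the infinitesimal rotations about the line of $Z_{i-1}$.

We claim that $\mathcal M\ge c\theta^4$ w.o.p. A linear form on the Lie algebra of rigid motions is a pair $(\Xi,\mathbf b)$ of a two-form and a vector. Its restriction to the rotations about the line of $(x,v)$ is the restriction of $\Xi-\mathbf b\wedge x$ to $v^\perp$. If this vanishes at $z_*$, then $\Xi=e_1\wedge\mathbf u$ with $\mathbf u\perp e_1$. Write the line of $Z_1$ as $\{y+r(e_1+w)\}$ with $y,w\perp e_1$. On the vectors $\mathbf p-(\mathbf p\cdot w)e_1$, $\mathbf p\perp e_1$, the restriction at $Z_1$ is then
\begin{equation}\label{poly}
\mathbf u\wedge w-\mathbf b^\perp\wedge y+b_1\,w\wedge y .
\end{equation}
Since $d-1\ge2$, this polynomial in $(w,y)$ is nonzero unless $\mathbf u=\mathbf b=0$. By Lemma \ref{weak}(ii), $(\theta^{-1/2}w,\theta^{-3/2}y)$ has the same limit in law as for the momentum diffusion. That limit is the nondegenerate Gaussian vector $\sqrt{2D}\,(B_1,-\int_0^1r\,dB_r)$, where $B$ is a Brownian motion in $\R^{d-1}$. By compactness, \eqref{poly} has size at least $c\theta^2(|\mathbf u|+|\mathbf b|)$ with probability at least $1/2$.

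It follows that for every unit form, with probability at least $1/2$, its restriction at $Z_0$ or at $Z_1$ has size at least $c\theta^2$, with a smaller $c$. The operators $\mathrm{Ad}(g_i)^{\pm1}$ are bounded, so the same holds conditionally at each step. A union bound over a net of $\theta^{-C}$ unit forms proves the claim, since $2^{-n}$ is negligible.

Let $\vartheta$ be a smooth cut-off in $\det\mathcal M$, equal to $1$ when $\mathcal M\ge c\theta^4$, on whose support $\|\mathcal M^{-1}\|\le\theta^{-C}$. Define $S'f(z_*)=\E[\vartheta f(Z_n)]$. This measure is invariant under $SO(d-1)$, so it extends to a kernel commuting with rigid motions.

The derivative $\partial_{ij}$ along $O_i\mapsto e^{r\mathsf a_j}O_i$ preserves Haar measure, and $\partial_{ij}f(Z_n)=(\xi_{ij}f)(Z_n)$. Every $\xi$ in the Lie algebra equals $\sum\langle\xi_{ij},\mathcal M^{-1}\xi\rangle\xi_{ij}$. Integrating by parts $k$ times gives
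\[
|\E[\vartheta\,(\xi_1\cdots\xi_kf)(Z_n)]|\le\theta^{-C_k}\|f\|_{L^\infty}
\]
for unit $\xi_1,\dots,\xi_k$. These fields span the tangent spaces of $\Gamma$. Sobolev embedding gives the $C^1$ bound in the second variable, and invariance gives it in the first. \qed

\subsection{The cells and the first scale}

Let $\rho=\sigma^{C_0+4}$. Partition $\Gamma$ into \emph{cells}. Each cell is the product of a cube of side $\rho\ell$ and the radial projection of a small square from a grid of mesh about $\rho$ on the faces of $[-1,1]^d$. The partition is invariant under $\Rv$, and cells have volume of order $\rho^{2d-1}\ell^d$. Let $\Pi$ be the average over cells, and put
\[
Q_t=\Pi\T_t\Pi,\qquad Q_t(A,B)=\frac1{|A|}\int_A\T_t1_B\,dz .
\]
Define $P_t(A,B)$ in the same way. The kernel $Q_t$ is random and reversible.

Let $\hat S$ be obtained by replacing the density of $S'$ by its supremum on each pair of cells. Then $\|\hat S-S'\|\le C\sigma^4$. Lemma \ref{smooth} and the smoothness of $p_{\ell/8}$ give
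\begin{equation}\label{hatS}
\begin{gathered}
S\le\hat S+S''\ \text{ with $\|S''\|$ negligible},\qquad \hat S=\Pi\hat S\Pi,\qquad\|\hat S\|\le1+\sigma^2,\\
\|\hat SP_{\ell/8}-P_{\ell/8}\|+\|P_{\ell/8}\hat S-P_{\ell/8}\|\le\sigma^2 .
\end{gathered}
\end{equation}
Similarly $\|\Pi P_t\Pi-P_t\|\le C\rho$ for $t\ge\ell/2$.

\begin{proposition}\label{base}
For $\ell/2\le t\le n_*\ell$ and every cell $A$, w.o.p.\ $\sum_B|Q_t(A,B)-P_t(A,B)|\le\sigma$.
\end{proposition}
\pf Cut $[0,t]$ into $n\le\sigma^{-1}$ equal pieces of clock length in $[\tau/2,\tau]$, and apply the restart coupling at each cut. By \eqref{junction}, up to a negligible event, the coupling fails only if two nonadjacent pieces of the restarted path come within distance $6$.

Given the pieces up to number $j-2$, the start of piece $j$ has density at most $\sigma^{-C_0}\ell^{-d}$, up to a negligible measure. This follows from Lemmas \ref{weak}(i) and \ref{smooth}. By (F1), the states that come within $6$ of a given earlier piece in time $2\tau$ have volume at most $C\tau^2$. Hence
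\[
\|S_t-S_{t/n}^n\|\le\sigma^{-C}\ell^{2-d}\le\sigma^{-C}\delta,\qquad\text{so that}\qquad |S_tf-P_tf|\le\sigma^{-C}\delta^{1/50}\|f\|_{C^3}.
\]
Approximate $1_B$ from above and below on a layer of width $\delta^{1/250}$. Since $p_t\le C\ell^{-d}$, we get $|\E Q_t(A,B)-P_t(A,B)|\le\sigma^{-C}\delta^{1/250}$.

The variable $Q_t(A,B)$ depends on $O(t^d)$ independent unit cubes of the medium. Changing one cube affects only the paths that come within $3$ of it. By (F1), this changes $Q_t(A,B)$ by at most $Ct/|A|$. The squares of these bounds sum to at most $\sigma^{-C}\ell^{2-d}$. McDiarmid's bounded difference inequality \cite{McD} gives $|Q_t(A,B)-\E Q_t(A,B)|\le\delta^{1/3}$ w.o.p. Only $\sigma^{-C}$ cells $B$ can be reached. \qed

\section{Splicing of trajectories}\label{spl}

\subsection{The splicing inequality}

Consider finitely many paths with given starting points. Cut each into pieces, alternately called \emph{blocks} and \emph{windows}, beginning and ending with a block. Each window has clock length $h$ and duration at most $2h$. Each block has a prescribed clock length and duration at most twice that length. More generally, a block may end at a point of $\V$, within a bounded duration, by any rule determined by the medium in its tube.

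A window is \emph{isolated} if the balls of radius $3$ about its two ends are disjoint, and its tube meets the tubes of all other pieces only in these balls.

The \emph{spliced} paths are defined by running the blocks in $\omega$ and the $i$-th window in an independent copy $\omega_i$. They carry a weight $\mathcal W$: the product, over all junctions, of the value of $\chi$ for the medium being entered.

\begin{lemma}\label{splice}
Let $F\ge0$ be a function of the pieces and of the configurations they see in their tubes. Let $\G$ be a set of media. Let $\G^+$ contain every medium that differs from one in $\G$ only in the tubes of arcs of duration at most $2h$, with one arc for each window. Then
\[
\E\big[1_\G(\omega)\,F(\text{true paths});\ \text{all windows are isolated}\big]\le\E\big[1_{\G^+}(\omega)\,\mathcal W\,F(\text{spliced paths})\big].
\]
\end{lemma}
\pf Let there be $m$ windows. Superpose $\omega=\omega_0,\omega_1,\dots,\omega_m$, and color each point by its index. Given the superposition, the colors are independent and uniform.

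Insert on the left the factor $\prod_i\chi^{\omega_i}(x_i)\chi^{\omega_i}(x_i')$, where $x_i,x_i'$ are the ends of the $i$-th true window. Its conditional mean given $\omega$ is one. When it is not zero it equals $p_0^{-2m}$, and the end balls of window $i$ contain neither color $0$ nor color $i$.

On this event, exchange the colors $0$ and $i$ in the tube of window $i$, for each $i$. The blocks see the same medium as before. Window $i$ now sees in $\omega_i$ what it saw in $\omega$. Thus the spliced paths of the new coloring are the true paths of the old one, and $\mathcal W=p_0^{-2m}$. The paths determine the tubes, so the recoloring is injective. It involves only the finitely many points in a fixed bounded region. Hence it preserves the measure onto its image. \qed

Given $\omega$, the spliced paths are independent. If a path has blocks of clock lengths $t_1,\dots,t_n$ and initial weight $\chi$, its weighted kernel is
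\begin{equation}\label{chain}
\T_{t_1}S\,\T_{t_2}S\cdots S\,\T_{t_n}.
\end{equation}

\subsection{An estimate of the contacts}

Two arcs are \emph{entangled} if, on one of them, the times at which it is within $r_*$ of the other cannot be covered by $(\tau/h)^{3/4}$ intervals of length $h$. The next lemma is proved in the Appendix.

\begin{lemma}\label{pair}
For every $z$, the expected volume of the set of $z'$ for which $\Phi_{[0,3\tau]}z$ and $\Phi_{[0,3\tau]}z'$ are entangled is negligible.
\end{lemma}

Cut each path into \emph{segments} $I_j=\Phi_{[j\tau,(j+1)\tau]}z$. Two segments are \emph{remote} if they lie on different paths or their indices differ by at least $3$. A \emph{contact time} is a time at which the current segment is within $r_*$ of a remote one. A \emph{slot} is a piece between the clock times $jh$ and $(j+1)h$. By \eqref{junction}, on regular paths a window without contact times is isolated.

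Let $\Lambda=\delta^{-\eta}\le\sigma^{-1/8}$ and $T\ge\ell$. A family of at most $J$ paths of duration at most $3n_*T$ is \emph{admissible} if
\begin{itemize}
\item each path is regular;
\item during any time interval of length $T$, each path spends at most $\Lambda\ell$ in any ball of radius $\ell$;
\item no two remote segments are entangled.
\end{itemize}
In such a family a segment is within $r_*$ of at most $C\Lambda Jn_*\log^4\ell$ others. Each remote one affects a proportion at most $C(h/\tau)^{1/4}=C\sigma^6\log\ell$ of its slots. Therefore
\begin{equation}\label{prop}
\text{in each segment, the proportion of slots with a contact time is at most }\sigma^{7/2}.
\end{equation}
The same bound holds for the proportion of contact times, and for any family of consecutive time intervals of length comparable to $h$.

\begin{proposition}\label{contact}
Suppose that $\sup_y|\{s\in[0,T]:|x(s)-y|\le\ell\}|\prec\ell$. Then w.o.p.\ a single path of duration $3n_*T$ is admissible.
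\end{proposition}
\pf The first two conditions hold w.o.p., on a time interval of any fixed multiple of this length, by Lemma \ref{regular} and (F3). Suppose the third fails, and take an entangled remote pair with the smallest difference of indices. By (F3) and a union bound we may assume that it is $(I_0,I_j)$, for a given $j\ge3$.

By minimality, $I_{j-1}$ is entangled with none of $I_0,\dots,I_{j-4}$. The count leading to \eqref{prop} gives a slot in $I_{j-1}$ that stays farther than $r_*$ from these segments. Take it as a window, followed by a block of clock length $4\tau$. By \eqref{junction}, applied to $I_{j-3},\dots,I_{j+4}$, the window is isolated. The first block contains $I_0$, and the first $3\tau$ units of duration of the last block contain $I_j$.

Sum over the polynomially many possible slots and apply Lemma \ref{splice}. On the spliced side the weight is bounded. Given $\omega$, the last block starts at a point $z'$ whose density is at most $\sigma^{-C_0}\ell^{-d}$, up to a negligible measure. The arcs $\Phi_{[0,3\tau]}z$ and $\Phi_{[0,3\tau]}z'$ are entangled in $\omega$. By Lemma \ref{pair} this has negligible probability. \qed

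\section{From one scale to the next}\label{ind}

\begin{theorem}\label{scales}
For every fixed $N$, the following hold with $T=\ell^N$.
\begin{itemize}
\item[{\rm(A)}] For $\ell\le t\le T$, $\ \sup_{s\le t}|x(s)-x(0)|\prec L_t$.
\item[{\rm(B)}] $\sup_y|\{s\in[0,T]:|x(s)-y|\le\ell\}|\prec\ell$.
\item[{\rm(C)}] For $\ell/2\le t\le T$ and every cell $A$, $\ \sum_B|Q_t(A,B)-P_t(A,B)|\prec\sigma$.
\end{itemize}
\end{theorem}

For $T=4\ell$, (A) and (B) are trivial, and (C) follows from Proposition \ref{base}. We assume all three for some $T\ge4\ell$ and prove them for $n_*T/4$. A number of steps depending only on $N$ and $d$ then reaches $\ell^N$. We fix $\Lambda=\delta^{-\eta}$ with $\eta$ arbitrarily small. It suffices to prove the new bounds with a loss $\Lambda^C$.

\subsection{The windows and the good media}

Fix a cell $A$ and a clock time $t\in[2\ell,n_*T/2]$. Put
\[
n=\min(n_*,\lfloor t/\ell\rfloor),\qquad u=t/n\in[\ell,T/2].
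\]
On each path, choose the $i$-th window uniformly among the slots inside the clock interval $[iu-u/4,iu+u/4]$, for $1\le i<n$. All choices are independent. The blocks have clock lengths $t_i\in[u/2,3u/2]$, which take polynomially many values. By \eqref{prop},
\begin{equation}\label{iso}
\text{for an admissible family, all windows are isolated with probability at least }1-\sigma .
\end{equation}

All kernels below have finite range, and only cells within distance $Ct$ of $A$ matter. Bounds on kernels refer to this region. Fix a large $N_1$, and let $\G$ be the set of media with the following properties.
\begin{itemize}
\item[(G1)] For each possible $t_i$ we have $Q_{t_i}=P_{t_i}+E_i+E_i'$. Here $E_i$ is reversible and vanishes for $|x-x'|>\Lambda L_u$, and
\[
\|E_i\|\le\Lambda\sigma,\qquad|E_i1|\le\sigma^2,\qquad\|E_i'\|\le\sigma^2 .
\]
\item[(G2)] For every cell and every unit ball, the points of the cell whose path meets the ball within duration $3u$ have volume at most $\Lambda\ell$.
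\item[(G3)] The points of $A$, and the pairs of points of $A$, whose paths of duration $2t$ are not admissible have volume at most $\delta^{N_1}$.
\end{itemize}

The event $\G$ holds w.o.p. For (G1), let $E_i$ be the part of $Q_{t_i}-P_{t_i}$ with $|x-x'|\le\Lambda L_u$. Its rows are bounded by (C), and its columns by reversibility. The remaining part is negligible by (A) and Lemma \ref{diff}(ii). Also $Q_{t_i}1=\Pi\chi$ up to a negligible error, and $|\Pi\chi-1|\le\delta^{1/2}$ w.o.p.\ because $\chi$ has finite range of dependence.

For (G2), a path that meets the unit ball spends a unit time in the concentric ball $\BB'$ of radius $3$. By (F1), for a cell $A'$ the volume in question is at most
\[
2\int_{\BB'\times\Sp}\big|\{s\in[0,3u+1]:\Phi_{-s}z\in A'\}\big|\,dz .
\]
This is $\prec\ell$ by (F2) and (B). It is enough to use a lattice of balls. Property (G3) follows from Proposition \ref{contact} and, for segments on different paths, from Lemma \ref{pair} and (F1).

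Let $\G^+$ be the set of media that differ from one in $\G$ only in at most $Jn$ tubes of arcs of duration at most $2h$. Such a change affects only the paths that come within $3$ of these tubes. By (G2) it changes each row of $Q_{t_i}$ by at most
\[
C\Lambda Jnh\ell/|A|\le\sigma^{-C}\ell^{2-d}\le\sigma^2,
\]
and by reversibility it changes each column by no more. Hence \emph{every medium in $\G^+$ satisfies {\rm(G1)}, with $\|E_i'\|\le2\sigma^2$}.

Let $\omega\in\G^+$. Start \eqref{chain} uniformly in $A$, and record only the cells at the ends of the blocks. By \eqref{hatS}, the resulting measure is bounded by that of the chain
\begin{equation}\label{cellchain}
Q_{t_1}\hat S\,Q_{t_2}\hat S\cdots\hat S\,Q_{t_n},
\end{equation}
plus a measure of negligible mass. Indeed, $\hat S\T_{t_i}1=\hat SQ_{t_i}1\le1+C\sigma^2$, so the terms containing $S''$ are negligible in total.

\subsection{The proof of (A) and (B)}\label{AB}

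Consider one path, started uniformly in $A$ with weight $\chi$. By invariance, any statement about its shape has the same probability as under $\PP_z$. W.o.p.\ it is admissible, and it stays within $\Lambda L_u$ of the last recorded cell, by (A) at the previous scale. By \eqref{iso} and Lemma \ref{splice}, the probability of an event concerning the recorded cells is at most twice its mass under \eqref{cellchain}, averaged over the windows and maximized over $\G^+$, plus a negligible term.

Each step of \eqref{cellchain} is $P_{t_i}$ plus an error of norm at most $C\Lambda\sigma$, and $n\Lambda\sigma\le\sigma^{1/2}$. Expand the product, taking absolute values of the errors. The terms with more than $\log\ell$ errors have negligible total mass. The other terms have bounded total mass. Each of them consists of at most $1+\log\ell$ runs of the momentum diffusion, sampled at intervals of order $u$. We need only count sequences whose jumps are at most $C\Lambda L_u$.

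W.o.p.\ each run has diameter at most $\Lambda L_t$. By \eqref{llt}, from any state the expected number of later sample points in a ball of radius $C\Lambda L_u$ is at most $C\Lambda^d\sum_jj^{-d/2}\le C\Lambda^d$. By the Markov property this number has an exponential tail on the scale $\Lambda^d$. Centering balls at the sample points, we see that w.o.p.\ no such ball contains more than $\Lambda^{d+1}$ points of a run.

Consequently, w.o.p.\ the true path moves by at most $\Lambda^2L_t$, and at most $\Lambda^{d+2}$ of its pieces enter any ball of radius $\ell$. Each piece spends at most $C\Lambda\ell$ there, by (B) at the previous scale. This proves (A) and (B) under $\PP_z$ up to clock time $t$, and so for durations up to $t/2$. They follow under $\PP$ by (F3), since a regular path has $\int_0^\tau\chi\,ds\ge1$ and may be restarted at a vacuum time before $\tau$.

The same comparison gives a fact that we need later. By \eqref{iso}, the joint law of the windows and the recorded cells is within $C\sigma^{1/2}$, in total variation, of that for the momentum diffusion sampled at the times $t_1+\dots+t_i$.

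\subsection{The product of the kernels}

For (C) we may assume that $t\ge n_*\ell$, so that $n=n_*$.

\begin{lemma}\label{product}
For $\omega\in\G^+$ and any choice of windows, the mass that \eqref{chain}, started uniformly in $A$, gives to a cell $B$ is at most
\[
y_B=P_t(A,B)+\Lambda^{d+5}\sigma|B|L_t^{-d}.
\]
\end{lemma}
\pf Insert $Q_{t_i}=P_{t_i}+E_i+E_i'$ into \eqref{cellchain} and expand. The terms with no factor $P_{t_i}$ have total norm at most $(C\Lambda\sigma)^n$, which is negligible. In every other term we use
\[
P_{t_i}=P_{\ell/8}P_{t_i-\ell/4}P_{\ell/8},\qquad\|P_{t_i-\ell/4}\|_\infty\le CL_u^{-d}=Cn^{d/2}L_t^{-d}.
\]
The terms containing an $E_i'$, or at least two factors $E_i$, then contribute to the density at most
\[
Cn^{d/2}(n\sigma^2+n^2\Lambda^2\sigma^2)L_t^{-d}\le C\sigma L_t^{-d}.
\]
In the remaining terms each $\hat S$ is adjacent to some $P_{t_i}$. By \eqref{hatS} we can delete all of them with an error of the same size. We are left with
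\[
P_{t-(n-1)h}+\sum_{i=1}^nP_{s_i}E_iP_{s_i'},\qquad s_i=\sum_{j<i}t_j,\quad s_i'=\sum_{j>i}t_j .
\]
The first density differs from $p_t$ by at most $C(nh/\ell)L_t^{-d}\le\sigma L_t^{-d}$.

For the sum, let $1<i<n$, $f=\Rv p_{s_i}(z_0,\cdot)$ and $g=p_{s_i'}(\cdot,z_1)$. The kernel $\tilde E=\Rv E_i$ is symmetric, because $E_i$ is reversible. So the density of the $i$-th term at $(z_0,z_1)$ is
\begin{equation}\label{dirichlet}
\langle f,\tilde Eg\rangle=-\frac12\iint\tilde E(z,z')\,[f(z)-f(z')]\,[g(z)-g(z')]\,dz\,dz'+\int fg\,\tilde E1\,dz .
\end{equation}
Suppose that $s_i\le s_i'$; the other case is symmetric. Then $s_i'$ is comparable to $t$, and the last term is at most $C\sigma^2L_t^{-d}$. By \eqref{llt}, on the support of $\tilde E$,
\[
|f(z)-f(z')|\le C\Lambda L_uL_{s_i}^{-d-1},\qquad|g(z)-g(z')|\le C\Lambda L_uL_{s_i'}^{-d-1}.
\]
The mass of $f$ outside a ball of radius $\Lambda L_{s_i}$ is negligible. Hence the double integral is at most
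\[
C\Lambda^{d+3}\sigma\,\frac{u}{\sqrt{s_is_i'}}\,L_t^{-d}\le\frac{C\Lambda^{d+3}\sigma}{\sqrt{(i-1)(n-i)}}\,L_t^{-d}.
\]
The sum of $((i-1)(n-i))^{-1/2}$ over $1<i<n$ is bounded independently of $n$. The terms $i=1$ and $i=n$ are each at most $C\Lambda\sigma L_t^{-d}$. \qed

\subsection{The proof of (C)}

Fix a cell $B$ and let $Y=Q_t(A,B)$. Then $Y^J$ is the mass, for the measure $(\chi\,dz/|A|)^{\otimes J}$ on $A^J$, of the $J$-tuples whose paths all lie in $B$ at clock time $t$, within duration $2t$.

Suppose that $\omega\in\G$ and $Y\ge y_B$. By (G3), the tuples that are not admissible have mass at most $CJ^2\delta^{N_1}Y^{J-2}$. Since $y_B$ is at least a fixed power of $\delta$, this is less than $Y^J/2$ when $N_1$ is large. For the admissible tuples we have \eqref{iso}. Lemma \ref{splice}, the conditional independence of the spliced paths and Lemma \ref{product} now give
\[
\E\big[Y^J;\ \G,\ Y\ge y_B\big]\le4\,y_B^J .
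\]
The quantity $(1+\sigma)^{-J}$ is negligible. Thus w.o.p.\ $Q_t(A,B)\le(1+\sigma)y_B$, simultaneously for all cells $B$ within reach.

Sum over the cells within $\Lambda L_t$ of $A$. The other cells carry negligible mass, by (A) at the new scale. We get
\[
\sum_B\big(Q_t(A,B)-P_t(A,B)\big)_+\le C\Lambda^{2d+5}\sigma .
\]
The total masses differ by at most $\sigma^2$, so (C) follows. This completes the proof of Theorem \ref{scales}. \qed

\section{The spatial diffusion: proof of Theorem \ref{thm}}\label{end}

It remains to return from the clock to true time, and from a start in the vacuum to the given initial condition. By Theorem \ref{scales}(B) and Proposition \ref{contact}, a path of any polynomial duration is admissible w.o.p. Let $\ell\log^3\ell\le s\le\ell^N$, and first work under $\PP_z$ with $z=(0,v)$.

\subsection{The position}

By \eqref{reg}, w.o.p.\ the clock and the duration differ by at most $\delta^{1/3}s$ on $[0,s]$. By (A), replacing one by the other changes the position by $\prec\delta^{1/6}L_s+\ell$. Averaging $z$ over its cell amounts to a rigid motion, which changes the position by $\prec\rho L_s$. Therefore (C), \eqref{llt} and Lemma \ref{diff}(ii) give, for $f$ bounded and Lipschitz,
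\begin{equation}\label{pos}
\Big|\E_zf(x(s)/L_s)-\int f(y/L_s)G_s(y)\,dy\Big|\prec\sigma+(\ell/s)^{1/2}.
\end{equation}

Now let $s/\ell$ be at least a positive power of $\ell$, and use the last paragraph of Section \ref{AB} with $t=s$. The number $n$ is then also at least a positive power of $\ell$. Between recorded cells the path moves by $\prec L_s/\sqrt n$, and so does the momentum diffusion. By Lemma \ref{diff}(ii), the process $x(rs)/L_s$, $0\le r\le1$, converges in law to the Brownian motion with generator $a_*\Delta$.

\subsection{The direction}

Let $u=\ell\log^2\ell$, and choose $j$ uniformly in $\{1,\dots,\lfloor\tau/h\rfloor\}$. End a first block at the first point $y$ of $\V$ reached after time $s-u-jh$. Follow it by a window, and then by a block of clock length $u'=u+(j-1)h$.

By \eqref{reg} the last block ends within $\prec\ell^{1/2}$ of time $s$, so its final direction is within $\prec\delta^{1/4}$ of $v(s)$. Also $|x(s)-y|\le2u$. By \eqref{prop} the window is isolated except with probability $O(\sigma)$.

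Apply Lemma \ref{splice}. On the spliced side the first block has its true law, and it is followed by the kernel $S\T_{u'}$. By \eqref{hatS} and (C), at the level of cells this kernel is bounded by $P_{u'}$ plus an error of mass $\prec\sigma$. Under $P_{u'}$ the direction is uniform up to a negligible error. For a Lipschitz function $0\le f\le1$ on $\Gamma$ we obtain
\[
\Big(\E_zf\big(x(s)/L_s,v(s)\big)-\E_z\int f\big(x(s)/L_s,v'\big)\,dv'\Big)_+\prec\sigma+(\ell/s)^{1/2}.
\]
Applying this also to $1-f$ gives the two-sided bound. Thus \eqref{pos} holds for functions of $(x,v)$, with a uniform limiting direction.

\subsection{The initial condition}

Let $X(0)=0$ and $K(0)=\bk$, and condition on the medium in $\BB(0,1)$. This fixes the energy $H_0(k_0)$, with $k_0=|\bk|+O(\eps)$. Run the path until a clock time chosen uniformly in $[1,2]$. Almost surely it is then at a state $z_1$ in the interior of $\V\times\Sp$. By Lemma \ref{regular}, w.o.p.\ this takes a duration at most $2\log^2\ell$, so the explored tube lies within $r_*/2$ of $z_1$.

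Apply the restart coupling. By \eqref{junction}, up to a negligible event, it fails only if the new path returns within $r_*$ of its starting point after time $3\tau$. By (F3), the probability of this is at most a constant times the expected proportion of contact times in a segment. That proportion is $O(\sigma)$ by \eqref{prop}. Thus, except with probability $O(\sigma)$, the path coincides after a delay at most $2\log^2\ell$ with a path of law $\PP_{z_1}$.

Take $s=H_0'(k_0)t\,\delta^{-1-2\alpha}$. Then
\[
\delta^{2+2\alpha}a_*L_s^2=a(k_0)t,\qquad(\ell/s)^{1/2}\le C\delta^\alpha .
\]
The function $a$ is locally Lipschitz, and $|K|=|\bk|+O(\eps)$ at all times. Finally, $\phi_\delta$ is the initial datum evaluated along the flow. By translation invariance, the left side of \eqref{mainest} is therefore $\prec\sigma+\delta^\alpha$ for $\phi_0$ of unit norm. This proves \eqref{mainest}. The convergence of the process follows from the same coupling. \qed

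\appendix
\section{The proof of Lemma \ref{pair}}

Only points $z'$ within $10\tau$ of $z$ matter, and we may assume that both paths are regular. If $v$ makes an angle at least $20/\log\ell$ with both $v'$ and $-v'$, all contacts occur in a time interval of length $Cr_*\log\ell<h$. If $v'$ is close to $-v$, replace $z'$ by $\Rv\Phi_{3\tau}z'$ and use (F1) and (F2). We may therefore fix $z'$, with $v=e_1$ and $|v'-e_1|\le C/\log\ell$.

Parametrize both paths by $r=x_1$ as in \eqref{slope}, over a range $4\tau$ starting from the larger initial level $r_0$. Both are adapted to $\F_r$. We stop if a slope exceeds a large multiple of $1/\log\ell$, which has negligible probability. Let $y(r)$ and $w(r)=y'(r)$ be the differences of the transverse positions and of the slopes. Away from the initial level, a contact implies $|y|\le2r_*$. It suffices to cover the levels where this holds by $\prec(\tau/h)^{2/3}$ intervals of length $h$.

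\subsection{The increments}

Fix a large constant $b$. Let $r_n=r_0+nb$, $\E_n=\E[\,\cdot\,|\F_{r_n}]$, and
\[
y_n=y(r_n),\qquad w_n=\E_nw(r_n+2),\qquad \bar y_n=\min(|y_n|,1).
\]
Then $|w_n-w(r_n)|\le C\eps(\bar y_n+|w_n|)$. Write $\Delta$ for the increment from $n$ to $n+1$. Constants $C$ may depend on $b$, while constants $C'$ do not.

On $[r_n,r_{n+1}+2]$, compare the two paths with their tangent lines at level $r_n$. Each deviates from its line by $O(\eps)$, and the two deviations differ by $O(\eps(\bar y_n+|w_n|))$. Since $U\in C^3$, replacing the paths by the lines changes the difference of the two values of $F$ by $O(\eps(\bar y_n+|w_n|))$. Beyond level $r_n+2$, the force along a line has conditional mean zero. As $\E_n\Delta w_n=\E_n[w(r_{n+1}+2)-w(r_n+2)]$, we get
\begin{equation}\label{mean}
|\Delta w_n|\le C\eps(\bar y_n+|w_n|),\qquad|\E_n\Delta w_n|\le C\delta(\bar y_n+|w_n|).
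\end{equation}
The same comparison, together with the smallness of the slopes, gives
\[
\Big|\Delta w_n-\eps\int_2^b\big[\nabla^\perp U(x_n+y_n+re_1)-\nabla^\perp U(x_n+re_1)\big]dr\Big|\le\eps(C'\bar y_n+C|w_n|),
\]
where $x_n$ is the position of the first particle. The field in this integral is independent of $\F_{r_n}$ and has finite range. Hence
\begin{equation}\label{cov}
\big|\E_n[\Delta w_n\otimes\Delta w_n]-\delta b\,\mathcal C(y_n)\big|\le\delta\big(C'\sqrt b\,\bar y_n^2+C|w_n|(\bar y_n+|w_n|)\big).
\end{equation}
Here, with $\hat R_U$ the power spectrum of $U$,
\[
\mathcal C(y)=c_d\int_{e_1^\perp}(1-\cos\xi\cdot y)\,\xi\otimes\xi\,\hat R_U(\xi)\,d\xi .
\]
The spectrum is radial and not zero. So, with $\nu$ bounded above and below,
\begin{equation}\label{calC}
\operatorname{tr}\mathcal C(y)\ge c\min(|y|^2,1),\qquad\mathcal C(y)=\nu\,(|y|^2I+2\,y\otimes y)+O(|y|^3).
\end{equation}

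\subsection{The separation of close trajectories}

Let
\[
\lambda=(\nu\delta)^{1/3},\qquad u_n=y_n+w_n/\lambda,\qquad q_n=|y_n|^2+|u_n|^2,\qquad\vartheta_n=|u_n|^2/q_n .
\]
Suppose that $q_n\le q_*$, a small constant. Then
\[
\Delta y_n=b\lambda(u_n-y_n)+O(\lambda^{3/2}q_n^{1/2}),\qquad\Delta u_n=\Delta y_n+\Delta w_n/\lambda,\qquad|\Delta\log q_n|\le C\lambda^{1/2}.
\]
The matrix $|y|^2I+2y\otimes y$ on $\R^{d-1}$ has trace $(d+1)|y|^2$ and norm $3|y|^2$. Take $b$ large, then $q_*$ small, then $\delta$ small. Taylor's formula and \eqref{mean}--\eqref{calC} give
\[
\E_n\Delta\log q_n\ge b\lambda\Big[2(2\vartheta_n-1)+(1-\vartheta_n)(d+1-6\vartheta_n)-\frac14\Big]\ge\frac{b\lambda}4 .
\]
The last inequality holds because $d\ge3$ and $6\vartheta^2-6\vartheta+2\ge1/2$.

Fix $N$. If $q_n<\delta^{2N}$ for some $n$, the second path spends a time $\delta^N$ within $C\delta^N$ of one of at most $4\tau$ states of the first. By (F1), such $z'$ have volume at most $C\tau^2\delta^{(2d-2)N}$. As $N$ is arbitrary, we may discard them. Azuma's inequality for $\log q_n$ then shows that, w.o.p., every interval of length $\lambda^{-1}\log^2\ell$ contains a level $r_n$ with $q_n>q_*$.

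After such a level, on an interval of length $\lambda^{-1}\log^{-3}\ell$, regularity shows that $w/\lambda$ changes by $O(\log^{-1/2}\ell)$. Thus $y$ is an affine function there, up to an error $o(\log^{-3}\ell)$. Since $|y_n|+|w_n|/\lambda\ge c$, we have $|y|\ge c\log^{-3}\ell$ on at least half of that interval. We conclude that, w.o.p.,
\begin{equation}\label{sep}
\text{every interval of length $h$ contains at least $ch\log^{-5}\ell$ levels $r_n$ with }|y_n|\ge c\log^{-3}\ell .
\end{equation}

\subsection{The number of contacts}

Let $g=h^{2/3}\tau^{1/3}$ and $w_*=C\eps\sqrt g\,\log\ell$. Here $C$ is chosen so that, by regularity, $w$ changes by at most $w_*/2$ over a distance $g$.

Suppose that $|y(r)|\le2r_*$ and $|w(r)|\ge w_*$. Then $|y(r')|>2r_*$ whenever $8r_*/w_*<|r'-r|\le g$. So all contacts of this kind are covered by $C\tau/g=C(\tau/h)^{2/3}$ intervals of length $h$.

It remains to cover the levels with $|w|\le w_*$. The function $f(w)=(w_*^2+|w|^2)^{1/2}$ is convex and $1$-Lipschitz, and its Hessian is at least $c/w_*$ on $|w|\le4w_*$. Hence
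\[
\frac c{w_*}\sum_n|\Delta w_n|^2\,1\{|w_n|\le3w_*\}\le f(w_{\rm last})-f(w_0)-\sum_n\nabla f(w_n)\cdot\Delta w_n\prec\eps\sqrt\tau .
\]
The last bound uses regularity, \eqref{mean} and Azuma's inequality. By Azuma's inequality again, we may replace $|\Delta w_n|^2$ by its conditional mean, at a cost $\prec\delta\sqrt\tau$ in the sum. By \eqref{cov} and \eqref{calC}, that mean is at least $c\delta\log^{-6}\ell$ when $|y_n|\ge c\log^{-3}\ell$ and $|w_n|\le3w_*$. The number of such $n$ is therefore $\prec w_*\sqrt\tau/\eps\prec\sqrt{g\tau}$.

Cut the range of levels into intervals of length $h$. If one of them contains a level with $|w|\le w_*$, then $|w_n|\le3w_*$ throughout it. By \eqref{sep}, the number of such intervals is $\prec\sqrt{g\tau}/h=(\tau/h)^{2/3}$. Since $\tau/h$ is at least a positive power of $\ell$, w.o.p.\ the arcs are not entangled. \qed

\end{document}
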